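\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title[Complete toric self-dual Einstein metrics]
{The classification of complete toric self-dual Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete self-dual Einstein $4$-manifolds of negative scalar
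curvature with two commuting Killing vector fields, making no assumption on
their topology or their behaviour at infinity. They are parameterized by
holomorphic self-maps of the upper half-plane, together with a concave
piecewise linear function when there are special orbits. The manifolds which
occur are $T^k\times\R^{4-k}$ with $k\leq3$, and the finite or infinite linear
plumbings of spheres with all self-intersection numbers at least $3$.
\end{abstract}
\maketitle

\section*{Introduction}

A complete self-dual Einstein (SDE) manifold of positive scalar curvature is
$S^4$ or $\C P^2$. There is no such rigidity when the scalar curvature is
negative. H.~Pedersen \cite{Pe} wrote down complete deformations of the
hyperbolic metric on the ball, C.~LeBrun \cite{Le} found infinitely many
moduli, and O.~Biquard \cite{Bi} described the metrics near the hyperbolic one
by their conformal infinities. For symmetry group $SU(2)$, the complete
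examples were listed by N.~Hitchin \cite{Hi}.

SDE metrics with two commuting Killing fields are called \emph{toric}. Building
on work of D.~Joyce \cite{Jo}, D.~Calderbank and H.~Pedersen \cite{CP}
expressed them locally in terms of an eigenfunction $F$ of the Laplacian on the
hyperbolic plane. This leaves the global question of which eigenfunctions, on
which domains, give complete metrics. C.~Boyer, D.~Calderbank, K.~Galicki and
P.~Piccinni \cite{BCGP} studied it for the quaternion K\"ahler quotients of the
quaternionic hyperbolic plane by one-parameter groups, where $F$ has three
poles counted with multiplicity. They obtained finite dimensional families on
$\R^4$, on $S^1\times\R^3$ and on disc bundles over $S^2$, and pointed out how
little was known about complete toric metrics in general.

Many other examples have been found. Calderbank and M.~Singer \cite{CS1}
constructed infinite dimensional families on finite linear plumbings of spheres
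with self-intersection numbers $e_j\geq3$, and showed that this inequality is
necessary. In \cite{CS3} they constructed a metric on each semi-infinite
plumbing with $3\leq e_j\leq N$. Boundary value problems for the Toda equation
have recently given circle-invariant examples, with and without cusps, in work
of M.~Li and H.~Liu \cite{LL1,LL2} and of S.-Y.~A.~Chang and Liu \cite{ChL}.

Less is known in the converse direction. Compact toric SDE orbifolds of
\emph{positive} scalar curvature were classified in \cite{CS2}. In the negative
case, the closest result is that of B.~Araneda, J.~Lucietti and V.~Rallabhandi
\cite{ALR}. They assume that one of the conformal K\"ahler structures is global
and extends to an ALE manifold with no further fixed points, and prove that $F$
is then a finite sum of poles.

In this paper we classify all complete toric SDE manifolds of negative scalar
curvature. The free datum turns out to be the map $\tau$ from the orbit space
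to the hyperbolic plane. It is holomorphic, but it need not be injective,
unbranched or regular at infinity. Once $\tau$ and the special orbits are
given, completeness forces the choice of $F$. Writing $\cH$ for the upper
half-plane, we find three types (Theorem~\ref{main}):
\begin{enumerate}
\item[(I)] $\tau\colon\cH\to\cH$ is any holomorphic map, and $F$ is the
positive eigenfunction, unique up to scale, which vanishes along $\R$;
\item[(II)] $\tau$ is periodic, and the manifold is a cyclic quotient of one of
type (I);
\item[(III)] $\tau$ is any holomorphic map which is real along $(0,\infty)$,
and $F$ solves a Dirichlet problem with concave piecewise linear data along
$(0,\infty)$ and zero data along $(-\infty,0)$.
\end{enumerate}
All such data give complete metrics, and there are no others. As a consequence
we determine the underlying $4$-manifolds (Corollary~\ref{top}). In particular,
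the bound $e_j\leq N$ of \cite{CS3} is unnecessary, doubly infinite chains
occur, and every admissible plumbing carries a family of complete metrics
parameterized by the probability measures on a half-line. We do not address the
separate question of which conformal structures arise as conformal infinities.

Section~1 recalls the Ansatz of \cite{CP}, in a form which allows branch
points, and states the theorem. Sections~2 and~3 construct the metrics. The
description of special orbits by piecewise linear boundary values is due to
Calderbank and Singer \cite{CS1,CS2,CS3}. Our proof of nondegeneracy is an
argument of Rad\'o--Kneser type, as in \cite{Al}. Sections~4 and~5 prove the
converse. They rest on two facts: the gradient lines of the area of the orbits
are quasi-geodesics in the Poincar\'e metric of the orbit space, and the limits
of the momentum maps along these lines have a convexity property. Section~6
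treats topology and moduli.

\section{Hyperbolic Eigenfunctions and Holomorphic Maps}

Manifolds are connected and oriented, and from now on SDE means $W^-=0$ and
$\mathrm{Ric}=-3g$. Let $\g$ be a real vector space of dimension two and
$\Lambda\subset\g$ a discrete subgroup. Then $G=\g/2\pi\Lambda$ is $T^2$,
$S^1\times\R$ or $\R^2$.

\begin{definition}
A toric SDE manifold is an SDE manifold with an effective, proper, isometric
action of such a group $G$.
\end{definition}

Any complete SDE manifold with two linearly independent commuting Killing
fields is toric in this sense. Indeed, the closure of the group they generate
is some $T^a\times\R^b$ with $a+b\geq2$, and this has a closed connected
subgroup of dimension two.

Fix a basis $K_1,K_2$ of $\g$, with dual coordinates $\phi,\psi$, and put
$\ell_K(t)=a+bt$ for $K=aK_1+bK_2$. Let $\Sigma$ be a Riemann surface and
$\tau=\eta+i\rho\colon\Sigma\to\cH$ a holomorphic map, possibly constant. The
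symbols $\nabla$ and $\Delta$ denote the Euclidean operators in a local
coordinate $z=x+iy$. An \emph{eigenfunction} is a real solution of
\begin{equation}\label{eig}
\Delta F=\tfrac34\lambda F,\qquad\lambda=|\tau'|^2/\rho^2.
\end{equation}
In terms of $f=\sqrt\rho\,F$, this reads $\Delta f=\nabla\rho\cdot\nabla
f/\rho$. The equation obeys the maximum principle, and its solutions are
subharmonic where they are positive.

For $K\neq0$, both $F_K=|\ell_K(\tau)|/\sqrt\rho$ and $F_K^{-3}$ are
eigenfunctions. The function $2\log F_K$ is the pullback of a Busemann function
of $\cH$. Hence $|\nabla\log F_K|=\frac12\sqrt\lambda$, and at a given point
every vector of this length occurs for some $K$.

For a positive eigenfunction $F$ we set $u=\log F$ and
\begin{equation}\label{E}
E=|\nabla u|^2-\frac\lambda4
=\frac{|\nabla f|^2}{f^2}-\frac{\nabla\rho\cdot\nabla f}{\rho f}
=-\Delta\log f.
\end{equation}
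The last equality is equivalent to \eqref{eig}. Note that \emph{$E$ vanishes at
a point if and only if some $F/F_K$ is critical there}. Where $E>0$ we define a
metric on $\Sigma\times G$ by
\begin{equation}\label{metric}
g=E\,|dz|^2+E^{-1}|\Theta|^2,\qquad
\Theta=\frac{\tau'}f\,d\psi-\frac{2f_z}{f^2}\,(d\phi+\tau\,d\psi),
\end{equation}
and use the orientation opposite to $dx\wedge dy\wedge d\phi\wedge d\psi$. For
$z=\tau$ this is the metric of \cite{CP}.

An oriented change of basis of $\g$ changes $\tau$ by a M\"obius transformation
and multiplies all the $F_K$ by one constant. We multiply $F$ by the same
constant. Then $g$ is unchanged, because $|\Theta(K)|=|\nabla(F_K/F)|$.

On an SDE manifold, let $I_1,I_2,I_3=I_1I_2$ be a local frame of anti-self-dual
almost complex structures. We take it to be orthonormal, and write
$\omega_a=g(I_a\,\cdot,\cdot)$, $\omega=\sum\omega_aI_a$ and
$[I,I']=2I\times I'$. The momentum map of a Killing field $K$ is
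$\mu_K=2(\nabla^gK)^-$. It satisfies
\begin{equation}\label{moment}
\nabla^g_Y\mu_K=\omega(Y,K)
\end{equation}
(see \cite{GL} or \cite[\S2]{CP}). The next result is essentially that of
\cite{CP}. We prove it because we need it at the zeros of $\tau'$ too. The
proof uses the formulation of the SDE equation by connections found, for
example, in \cite{FP}.

\begin{proposition}\label{local}
Let $(M,g)$ be a toric SDE manifold, and $M^0$ the open set where
$V=|K_1\wedge K_2|$ is nonzero. Then $M^0$ is a flat principal $G$-bundle over
a Riemann surface $\Sigma$. In flat trivializations $g$ has the form
\eqref{metric}, where $\tau$ and $F$ are globally defined on $\Sigma$ by
\begin{equation}\label{intrinsic}
V=F^{-2},\qquad|\mu_K|=F_K/F\quad(K\in\g).
\end{equation}
Conversely, \eqref{metric} is SDE and satisfies \eqref{intrinsic} wherever
$E>0$.
\end{proposition}

\begin{proof}
Write $\nabla^gI_a=\alpha\times I_a$ with $\alpha=\sum\alpha_aI_a$. The SDE
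condition says that $\Lambda^-$ has the same curvature as on hyperbolic space:
\begin{equation}\label{struct}
d\alpha_a+\alpha_b\wedge\alpha_c=\omega_a\qquad((a,b,c)\text{ cyclic}).
\end{equation}
If the frame is $K$-invariant, then $\alpha(K)=\mu_K$.

Since $\mu_{K_2}$ is $K_1$-invariant, \eqref{moment} gives
$\mu_{K_1}\times\mu_{K_2}=\omega(K_1,K_2)$, which has length $V$. So on $M^0$
there is a unique frame with
\[
\mu_{K_1}=f^{-1}I_1,\qquad\mu_{K_2}=f^{-1}(\eta I_1+\rho I_2),\qquad f,\rho>0.
\]
Together with $K_1$ it gives an invariant parallelization, so $G$ acts freely
on $M^0$. As $\omega_1$ and $\omega_2$ vanish on $(K_1,K_2)$, the structure
$I_3$ preserves the vertical and horizontal spaces, while $I_1,I_2$ exchange
them. Thus $I_3$ makes $\Sigma=M^0/G$ a Riemann surface.

For horizontal $Y$, the $I_3$ component of \eqref{moment} gives
$\alpha_1(Y)=\alpha_2(Y)=0$. Hence $\alpha_3$ is basic and
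$\beta=\alpha_1+i\alpha_2=(\vartheta_1+\tau\vartheta_2)/f$, where $\vartheta$
is the principal connection and $\tau=\eta+i\rho$. By \eqref{struct},
$\omega_1+i\omega_2=d\beta+i\alpha_3\wedge\beta$. This form vanishes on
horizontal pairs, so $\vartheta$ is flat and locally equals $(d\phi,d\psi)$. It
also has type $(2,0)$ for $I_3$. Contracting with $K_1$ and $K_2$, we see that
$-d\log f+i\alpha_3$ and $d\tau$ have type $(1,0)$. So $\tau$ is holomorphic,
$\alpha_3=-{*d\log f}$, and \eqref{struct} becomes
\[
\omega_1+i\omega_2=dz\wedge\Theta,\qquad
\omega_3=-\Delta\log f\,dx\wedge dy+\rho f^{-2}d\phi\wedge d\psi.
\]
With $E$ given by the middle expression in \eqref{E}, one computes
$\frac i2\Theta\wedge\bar\Theta=E\rho f^{-2}d\phi\wedge d\psi$. The identity
$\omega_1^2+\omega_2^2=2\omega_3^2$ is therefore $E=-\Delta\log f$, which is
\eqref{eig}. The forms $\omega_a$ are then the standard triple of the metric
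\eqref{metric}.

Conversely, given $\tau$ and $F$, define $\alpha_a$ and $\omega_a$ by these
formulae, so that \eqref{struct} holds. Differentiating it gives
$d\omega_a=\omega_b\wedge\alpha_c-\alpha_b\wedge\omega_c$. These equations
characterize the Levi-Civita connection on $\Lambda^-$. So $g$ is SDE and
$\mu_K=\alpha(K)$.
\end{proof}

\begin{definition}
A rod function on an open interval $P\subset\R$ is a continuous concave
function $f_0\colon P\to(0,\infty)$ of the following kind. A set of corners,
with no accumulation point in $P$, divides $P$ into consecutive intervals
$P_j$, the rods. On $P_j$ we have $f_0=\ell_{v_j}$ with $v_j\in\Lambda$
primitive, and consecutive vectors $v_j,v_{j+1}$ form a basis of $\Lambda$.
\end{definition}

There may be one rod, finitely many or infinitely many. No condition is imposed
at the ends of $P$. By concavity, $f_0=\min_j\ell_{v_j}$.

\begin{theorem}\label{main}
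Let $\tau\colon\cH\to\cH$ be any holomorphic map.
\begin{enumerate}
\item[(I)] There is a positive eigenfunction $F$, unique up to a constant
factor, which tends to zero at every point of $\R$. For any such $F$ we have
$E>0$, and \eqref{metric} is a complete SDE metric on $\cH\times G$.
\item[(II)] If $\tau(z+1)=\tau(z)$, then also $F(z+1)=F(z)$. For each $h\in G$
the metric in \textup{(I)} descends to the quotient by
$(z,\gamma)\mapsto(z+1,\gamma+h)$.
\item[(III)] Suppose that $\tau$ extends continuously to $(0,\infty)$ with real
values, and let $f_0$ be a rod function on $P=\tau((0,\infty))$. There is a
unique positive eigenfunction $F$ with $F\leq F_{v_j}$ for all $j$ and
\[
F\to0\ \text{ along }(-\infty,0),\qquad
\sqrt\rho\,F\to f_0\circ\tau\ \text{ along }(0,\infty).
\]
It has $E>0$. The metric \eqref{metric} extends to a complete smooth SDE metric
on the manifold obtained from $(\cH\cup(0,\infty))\times G$ by collapsing, over
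each closed rod, the circle generated by $v_j$.
\end{enumerate}
Conversely, for a suitable basis of $\g$, every complete toric SDE manifold is
isomorphic to one of these, by an equivariant orientation-preserving isometry.

For a fixed basis, two sets of data give isomorphic manifolds if and only if
they have the same type and differ by a substitution $z\mapsto az+b$, with
$a>0$ and $b\in\R$. Here $a=1$ and the elements $h$ agree in type
\textup{(II)}, and $b=0$ in type \textup{(III)}.
\end{theorem}

In type (III), $\tau$ extends by reflection to $\C\smallsetminus(-\infty,0]$
and $\tau'>0$ on $(0,\infty)$. So $P$ is an open interval and $\tau$ is a local
coordinate near $(0,\infty)$. We may pass to any oriented basis whose first
vector $K$ has $\ell_K>0$ on $P$. Taking $K_1=v_j$ gives $F_{v_j}=\rho^{-1/2}$,
so that $f\leq1$.

\section{Positive Eigenfunctions}

Let $d$ be the hyperbolic distance, of curvature $-1$, on $\cH$ or on the unit
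disc $\D$. The letters $c,C$ denote positive constants which may change from
line to line. Put $K(\theta)=K_1\cos\theta+K_2\sin\theta$ and $t=d(\tau,i)$.
The quadratic form $K\mapsto F_K^2$ has eigenvalues $e^{\pm t}$, so
\begin{equation}\label{Psi}
\int_0^{2\pi}F_{K(\theta)}\,d\theta=\Psi(t):=
\int_0^{2\pi}(e^t\cos^2\theta+e^{-t}\sin^2\theta)^{1/2}d\theta
\end{equation}
is an eigenfunction, and $\min_\theta F_{K(\theta)}^{-3}=e^{-3t/2}$.

\begin{lemma}\label{apriori}
Let $\tau\colon\D\to\cH$ be holomorphic. Let $F$ be a positive eigenfunction
with $F(0)=1$ which tends to zero along an open arc $B\subset\partial\D$,
possibly empty.
\begin{enumerate}
\item[(i)] $|u(z)-u(z')|\leq\frac32d(z,z')+C$, with $C$ an absolute constant.
\item[(ii)] If $Z\subset\overline\D$ is compact and
$Z\cap\partial\D\subset B$, then $F\leq C(1-|z|)$ on $Z\cap\D$, with $C$
depending only on $B$ and $Z$.
\item[(iii)] For fixed $B$, the pairs $(\tau,F)$ with $\tau(0)=i$ form a
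compact set in $C^\infty_{\mathrm{loc}}$.
\item[(iv)] If $B\neq\varnothing$, then $|\nabla u|>\frac12\sqrt\lambda$
somewhere. In particular no $F/F_K$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Schwarz--Pick lemma, $\lambda\leq4(1-|z|^2)^{-2}$. So the mean
$\bar F(r)$ of $F$ on $|z|=r$ is a radial supersolution of the equation
$\Delta F=3(1-|z|^2)^{-2}F$. This equation is solved by $\Psi=\Psi(d(z,0))$.
Hence $(r\Psi^2(\bar F/\Psi)')'\leq0$, so $\bar F/\Psi$ is nonincreasing and
$\bar F(r)\leq C(1-r)^{-1/2}$. As $F$ is subharmonic, the Poisson inequality
gives $F(z)\leq C(1-|z|)^{-3/2}$. Moving the origin, we get (i).

We also get $\int_\D F\leq C$. Extended by zero, $F$ is subharmonic across $B$.
By the mean value inequality it is uniformly bounded near $Z$, and comparison
with harmonic measure gives (ii). Part (iii) follows from (i), (ii), Montel's
theorem and interior elliptic estimates. Finally, if
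$|\nabla u|\leq\frac12\sqrt\lambda$ everywhere, then $F\geq e^{-d(z,0)/2}$,
contrary to (ii).
\end{proof}

We need two Phragm\'en--Lindel\"of principles. The first uses the subharmonic
form of the Denjoy--Carleman--Ahlfors theorem \cite[Ch.~8]{Ha}: if $N\geq2$
nonconstant, nonnegative, continuous subharmonic functions on $\C$ have
pairwise products zero, then they cannot all be $o(|z|^{N/2})$.

\begin{lemma}\label{DCA}
Let $F$ be a positive eigenfunction on $\cH$ tending to zero along $\R$. Then
$F\leq C(1+|z|)^{3/2}$. If $D_1,D_2$ are continuous subharmonic functions on
$\cH$ with $0\leq D_j\leq F$ and $D_1D_2=0$, then one of them is zero.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{apriori} with base point $ir$, $r\geq1$. On $|z|\leq r$ it
gives $F\leq CF(ir)\leq Cr^{3/2}$. Now use the quoted theorem with $N=4$, for
$D_1,D_2$ extended by zero and their reflections in $\R$.
\end{proof}

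\begin{lemma}\label{PL}
Let $D\leq C\rho^{-1/2}$ be an eigenfunction on $\cH$, and let $U$ be a union
of components of $\{D>0\}$. Suppose that at each point of
$\R\smallsetminus\{0\}$ one of the functions $D1_U$ and $\sqrt\rho\,D1_U$ tends
to zero. Then $U$ is empty.
\end{lemma}

\begin{proof}
The function $D_\eps=(D-\eps\rho^{-1/2})_+1_U$, extended by zero, is continuous
and subharmonic on $\C\smallsetminus\{0\}$. Since $\rho$ is positive and
harmonic, $\rho\geq cy/(1+|z|^2)$. Averaging over the disc of radius $|z|/2$
about $z$ gives $D_\eps(z)\leq C(|z|^{1/2}+|z|^{-1/2})$. The harmonic function
$\mathrm{Re}\,((-iz)^{3/4}+(-iz)^{-3/4})$ is at least $c(|z|^{3/4}+|z|^{-3/4})$
on $\cH$. By the maximum principle, every positive multiple of it dominates
$D_\eps$. So $D_\eps=0$ for every $\eps>0$.
\end{proof}

Near a rod we use $\tau$ as a coordinate, so that $\Delta f=f_\rho/\rho$. The
following is a local version of the Poisson formula of \cite{CS1,CS3}.

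\begin{lemma}\label{rep}
Let $f$ be continuous on $\{|\tau|\leq r,\ \rho\geq0\}$ and satisfy
$\Delta f=f_\rho/\rho$ in the interior. Suppose that its values $f_0$ on
$[-r,r]$ are concave and Lipschitz. Then, with $\nu=-\frac12f_0''\geq0$ on
$(-r,r)$,
\begin{equation}\label{repr}
f=a+b\eta-\int|\tau-q|\,d\nu(q)+\rho^2R,
\end{equation}
where $R$ is a smooth function of $(\rho^2,\eta)$ for $|\tau|<r$. The numbers
$a,b$, the mass of $\nu$, and all derivatives of $R$ on compact sets are
bounded in terms of $r$, $\sup|f|$ and the Lipschitz constant. If $f\leq1$ and
$f\not\equiv1$, then $1-f\geq c\rho^2$ near $0$.
\end{lemma}

\begin{proof}
The functions $1$, $\eta$ and $|\tau-q|$ are solutions. Choose $a,b$ so that
the remainder $\rho^2R$ in \eqref{repr} vanishes on $[-r,r]$. Regard $\rho$ as
the radius in $\R^4$. Then $\rho^2R$ solves the equation exactly when $R$ is
harmonic in $\R\times\R^4$ off the axis. Here $R=o(\rho^{-2})$, so the axis is
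removable. Since $\rho^{-2}$ is integrable, $R$ is bounded in $L^1$, which
gives the estimates. For the last claim, $(1-f)/\rho^2$ is positive and
harmonic off the axis. The axis is polar, so this function extends to a
positive superharmonic function, which is locally bounded away from zero.
\end{proof}

\section{The Complete Metrics}

In this section we prove parts (I)--(III) of Theorem~\ref{main}. Let $B=\R$ in
type (I) and $B=(-\infty,0)$ in type (III).

\begin{proposition}\label{exist}
The eigenfunction $F$ exists and is unique as stated. In type \textup{(II)} it
is periodic.
\end{proposition}

\begin{proof}
Type (I) is a special case of Ancona's theory of Martin boundaries \cite{An},
but a direct argument is short. Work on $\D$, with $\infty$ corresponding to
$1$. Replace $\tau(z)$ by $\tau((1-1/n)z)$ and solve the Dirichlet problem with
nonzero, nonnegative, continuous data supported within $1/n$ of $1$. Normalize
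the solutions at $0$. By Lemma~\ref{apriori} a subsequence converges to the
required $F$.

If two solutions $F,\tilde F$ were not proportional, some $F-c\tilde F$ would
change sign. Its positive and negative parts would contradict Lemma~\ref{DCA}
for $F+c\tilde F$. If $\tau$ is periodic, uniqueness gives $F(z+1)=cF(z)$, and
the polynomial bound in Lemma~\ref{DCA} forces $c=1$.

For type (III), take $K_1$ to be one of the $v_j$, so that $f_0\leq1$. Choose a
continuous function $\chi\colon\cH\cup(0,\infty)\to[0,1]$ equal to
$f_0\circ\tau$ on $(0,\infty)$ and to $0$ for $x\leq0$. Exhaust $\cH$ by smooth
relatively compact domains $\Omega_n$, and solve the equation for $f$ on
$\Omega_n$ with boundary values $\chi$. The solutions $f_n$ take values in
$[0,1]$, and a subsequence converges to a solution $f$.

On a small half-disc about $\tau^{-1}(q)$, $q\in P$, the solutions
$f_0(q)\pm(\eps+C|\tau-q|)$ are barriers. So $f\to f_0\circ\tau$ along
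$(0,\infty)$. The functions $\rho^{-1/2}f_n$, extended by zero, are subharmonic
on $\{x<0\}$ and locally bounded by $C|y|^{-1/2}$. As in the proof of
Lemma~\ref{apriori}(ii), they are uniformly $O(y)$ near each point of $B$. So
$F\to0$ along $B$. Lemma~\ref{PL}, applied to $F-F_{v_j}$ and to the difference
of two solutions, gives the remaining claims.
\end{proof}

\begin{proposition}\label{pos}
In types \textup{(I)} and \textup{(III)}, $E>0$ on $\cH$.
\end{proposition}

\begin{proof}
We first show that each set $\{F>cF_K\}$ has at most one component. In type (I)
this is Lemma~\ref{DCA}, applied to the functions $(F-cF_K)1_U$ for two
components $U$. In type (III), concavity shows that
$\{q\in P:f_0(q)>c|\ell_K(q)|\}$ is an interval. If it is nonempty, one
component contains a neighbourhood in $\cH$ of the corresponding part of
$(0,\infty)$. All remaining components are excluded by Lemma~\ref{PL}.

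The quotient $F/F_K$ solves $\mathrm{div}(F_K^2\nabla\,\cdot)=0$, and it is
nonconstant by Lemma~\ref{apriori}(iv). Suppose that it has a critical point
$z_0$, with value $c$. The leading term of $F/F_K-c$ at $z_0$ is then a
harmonic polynomial of degree $k\geq2$. So there are $k$ sectors at $z_0$ in
which $F>cF_K$, separated by sectors in which $F<cF_K$. Joining two of the
former inside $\{F>cF_K\}$, we obtain a Jordan curve through $z_0$ on which
$F\geq cF_K$ and which encloses points with $F<cF_K$. This contradicts the
maximum principle. Hence $E$ has no zeros, and it is positive by
Lemma~\ref{apriori}(iv).
\end{proof}

Completeness will follow from an estimate which is uniform over all data.

\begin{proposition}\label{lower}
There is an absolute constant $c>0$ such that
$E(z)\geq c\,\mathrm{dist}(z,B)^{-2}$, the distance being Euclidean.
\end{proposition}

\begin{proof}
\emph{Away from the rods.} Fix a nonempty open arc of $\partial\D$. Consider
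all pairs $(\tau,F)$ on $\D$ with $E>0$ everywhere and $F\to0$ along this arc.
We claim that $E(0)$ has a positive lower bound. If not, normalize by a change
of basis and a scaling, and use Lemma~\ref{apriori}(iii). We get a limit pair
with $E(0)=0$, so some $F/F_K$ is critical at $0$. This function is nonconstant
by Lemma~\ref{apriori}(iv). As in the last proof, its gradient has an isolated
zero of index $1-k\neq0$. Such a zero persists under $C^1$ perturbation, which
contradicts $E>0$ for the approximating pairs.

Now use $z$ as the centre of the disc. This gives $E\geq c/y^2$ in type (I). In
type (III) the harmonic measure of $B$ at $z$ is $\arg z/\pi$, so
$E\geq c(\delta)/y^2$ wherever $\arg z\geq\delta$.

\emph{Near the rods.} It remains to show that $|z|^2E\geq c$ when $\arg z$ is
less than some absolute constant $\delta$. If this fails, then after dilations
there are data $(\tau_n,f_n)$ of type (III) and points $z_n\to1$ with
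$E_n(z_n)\to0$. Take $K_1$ to be the vector of a closed rod containing
$\tau_n(1)$, and choose $K_2$ so that $\tau_n(1)=0$ and $\tau_n'(1)=1$. Then
$0<f_n\leq1$ and $f_n(1)=1$. The Nevanlinna representation \cite{Do} takes the
form
\begin{equation}\label{Nev}
\tau_n(z)=\int_{[0,\infty]}\frac{(z-1)(1+q)}{z+q}\,d\sigma_n(q)
\end{equation}
with $\sigma_n$ a probability measure. Passing to a subsequence, we may
therefore assume that $\tau_n\to\tau$ on $\C\smallsetminus(-\infty,0]$ and
$f_n\to f$ on $\cH$. By Lemma~\ref{apriori}(ii), $\rho^{-1/2}f$ tends to zero
along $B$. So $f\not\equiv1$, by Lemma~\ref{apriori}(iv).

The $\tau_n$ are coordinates near $1$ whose images contain a fixed disc. The
boundary values of $f_n$ are concave and lie in $(0,1]$, so they are uniformly
Lipschitz on a smaller interval. Thus Lemma~\ref{rep} applies uniformly, and we
may assume that the terms $a_n,b_n,\nu_n,R_n$ in \eqref{repr} converge. In the
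coordinate $\tau_n$ we have
\[
f_n^2E_n=|\nabla f_n|^2+f_nH_n,\qquad
H_n=-\frac{\partial_\rho f_n}\rho
=\int\frac{d\nu_n(q)}{|\tau-q|}-2R_n-\rho\,\partial_\rho R_n.
\]
Since $f_n(z_n)\to1$, it follows that $\limsup H_n(z_n)\leq0$. Truncating the
kernel and passing to the limit gives $\int d\nu(q)/|q|\leq2R(0)$. But
$|i\rho-q|-|q|\leq\rho^2/(2|q|)$. So \eqref{repr} yields
\[
f(i\rho)\geq1-\rho^2R(0)+\rho^2R(i\rho)=1-o(\rho^2),
\]
contradicting the last assertion of Lemma~\ref{rep}.
\end{proof}

The following computation is of the same kind as those in \cite{Jo,CS1,CS3}.

\begin{proposition}\label{smooth}
In type \textup{(III)} the metric extends smoothly over the rods and corners.
\end{proposition}

\begin{proof}
At an interior point of a rod, take $K_1=v_j$ and $z=\tau$. Then $\phi$ has
period $2\pi$, and $f=1+\rho^2R$ by Lemma~\ref{rep}. Put $H=-f_\rho/\rho$. Both
$H$ and $E$ are smooth in $(\rho^2,\eta)$. They agree at $\rho=0$, where they
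are positive by Proposition~\ref{lower}. Moreover
\[
f^2\Theta=(f-\eta f_\eta-\rho f_\rho)\,d\psi-\rho^2R_\eta\,d\phi
-i\rho\bigl(H\,d\phi+(\eta H+f_\eta)\,d\psi\bigr).
\]
Hence $g$ equals $E(d\eta^2+d\rho^2+\rho^2d\phi^2)$ plus a quadratic form in
$d\psi$ and $\rho^2d\phi$ whose coefficients are smooth in $(\rho^2,\eta)$. At
$\rho=0$ the coefficient of $d\psi^2$ is $1/E$. So $g$ is a smooth metric when
$(\rho,\phi)$ are read as polar coordinates.

At a corner, take $K_1=\frac12(v_j+v_{j+1})$ and $K_2=\frac12(v_j-v_{j+1})$.
Then $f_0=1-|\eta|$ nearby, and $f=1-|\tau|+\rho^2R$. Put $\tau=z^2$ with
$z=r_1+ir_2$ in the first quadrant. Then $f=1-r_1^2-r_2^2+4r_1^2r_2^2R$ is
smooth in $(r_1^2,r_2^2)$. So is $E=-\Delta\log f$, and $E(0)=4$. Under
$z\mapsto\pm\bar z$, each $\Theta(K)$ changes to $\pm\overline{\Theta(K)}$.
Thus every $g(K,K')$ is smooth and even in $r_1$ and in $r_2$.

Let $\partial/\partial\theta_k$ be the rod vector which vanishes along $r_k=0$.
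By the previous case its squared length is $Er_k^2+O(r_k^4)$, and the inner
product of the two vectors vanishes along both edges. Therefore
\[
g=E\sum_k(dr_k^2+r_k^2d\theta_k^2)+\sum_{k,l}b_{kl}\,(r_k^2d\theta_k)(r_l^2d\theta_l),
\]
with $b_{kl}$ smooth in $(r_1^2,r_2^2)$. The two vectors form a basis of
$\Lambda$, so this is a smooth metric on a neighbourhood of $0$ in $\R^4$.
\end{proof}

By Proposition~\ref{lower}, the orbit space $\cH$, or $\cH\cup(0,\infty)$, is
complete. The action is proper and isometric, so the $4$-manifold is complete
too. This proves (I)--(III).

\section{The Gradient Flow of the Orbit Area}

From now on $(M,g)$ is an arbitrary complete toric SDE manifold, and
$\Sigma,\tau,F$ are as in Proposition~\ref{local}.

We recall the consequences of the slice theorem \cite{OR}. The isotropy group
of a one-dimensional orbit is an abelian subgroup of $SO(3)$ containing
$SO(2)$, so it is a circle, generated by a primitive $v\in\Lambda$. At a fixed
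point the action is the standard one of $T^2$ on $\C^2$. Thus $M/G$ is a
complete surface with corners whose interior is $\Sigma$. We call its edges
rods. Each rod has a vector $\pm v$, and the two vectors at a corner form a
basis of $\Lambda$. Along a rod $|\mu_v|=1$, since $\nabla^gv$ generates a
rotation of unit speed in one plane.

Let $g_\Sigma=E|dz|^2$. Equations \eqref{eig} and \eqref{E} give
\begin{equation}\label{w}
w:=|du|_g^2=1+\frac\lambda{4E}\geq1,\qquad\Delta_{g_\Sigma}u=2w-3.
\end{equation}
Consider the vector field $X=\nabla u/|\nabla u|^2$ on $\Sigma$. It satisfies
$Xu=1$ and $|X|_g\leq1$.

\begin{lemma}\label{flow}
The universal cover $\tilde\Sigma$ is conformally a disc. It has global
coordinates $(u,s)\in\R^2$ with $X=\partial_u$, and $\Sigma$ is either
$\tilde\Sigma$ or its quotient by $s\mapsto s+1$. In the Poincar\'e metric of
$\tilde\Sigma$, the flow lines $\gamma_s$ satisfy
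\begin{equation}\label{qg}
C^{-1}|u-u'|-C\leq d(\gamma_s(u),\gamma_s(u'))\leq C|u-u'|+C.
\end{equation}
\end{lemma}

\begin{proof}
Since $u\to\infty$ at the boundary of $M/G$, the sets $\{|u|\leq C\}$ are
closed in $M/G$. As $X$ is bounded, its flow is complete. Hence
$\Sigma\cong\R\times\{u=0\}$, and $\{u=0\}$ is a line or a circle. If
$\tilde\Sigma$ were $\C$, then $\tau$ would be constant and $F$ would be a
positive harmonic function. It would then be constant, contrary to \eqref{w}.

The first inequality in \eqref{qg} is Lemma~\ref{apriori}(i). For the second,
use the conformal metric $\hat g=wg_\Sigma$, in which $|du|=1$. The level
curves of $u$ are complete for $g_\Sigma$, hence for $\hat g$. Parameterize the
curve $u=u_0$ by $\hat g$-arclength $q\in\R$, and extend $q$ by the flow. Then
\[
\hat g=du^2+a^2dq^2,\qquad a(u_0,q)=1,\qquad
\partial_u\log a=\Delta_{\hat g}u=2-3/w\in[-1,2).
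\]
On the strip $|u-u_0|<1$, harmonic functions therefore solve
$(ah_u)_u+(a^{-1}h_q)_q=0$ with $e^{-2}\leq a\leq e^2$. By Moser's Harnack
inequality \cite{Mo}, $h(\gamma_s(u))\leq Ch(\gamma_s(u_0))$ for
$|u-u_0|\leq\frac12$ and every positive harmonic $h$ on $\tilde\Sigma$, with
$C$ absolute. On a disc, the supremum of $h(z)/h(z')$ over such $h$ is
$e^{d(z,z')}$. The second inequality follows.
\end{proof}

Identify $\tilde\Sigma$ with $\D$. By the Morse lemma \cite[III.H.1.7]{BH},
each flow line, and each of its subrays, lies within a fixed distance of the
geodesic with the same ends. In particular $\gamma_s$ has two distinct
endpoints on $\partial\D$. The forward endpoint $\xi(s)$ is approached locally
uniformly in $s$ as $u\to\infty$, so $\xi$ is continuous. We write
\[
T(s_1,s_2)=\{u\geq0,\ s_1\leq s\leq s_2\},
\]
and let $A$ be the union of the interiors of the sets $\xi([s_1,s_2])$.

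\begin{lemma}\label{bdy}
\begin{enumerate}
\item[(i)] Each point of $A$ has a neighbourhood whose intersection with $\D$
lies in some $T(s_1,s_2)$, and $F\to\infty$ at each point of $A$.
\item[(ii)] If $\xi$ is nonconstant, then $A$ is an open arc, not the whole
circle, and it is dense in $\xi(\R)$. The set $\xi^{-1}(A)$ is an interval on
which $\xi$ is weakly monotone.
\item[(iii)] $F\to0$ at each point of $\partial\D$ outside the closure of
$\xi(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closure of $T=T(s_1,s_2)$ meets $\partial\D$ in $\xi([s_1,s_2])$. The
boundary of $T$ in $\D$ is a simple curve from $\xi(s_1)$ to $\xi(s_2)$. If
these points differ, then $T$ is one side of this crosscut, and
$\xi([s_1,s_2])$ is one of the two arcs joining them. If they coincide, the
curve closes up to a Jordan curve. The backward ray of $\gamma_{s_1}$ is not in
$T$ and ends at a different point, so $T$ is the inside of this curve, and
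$\xi([s_1,s_2])$ is a point. The sets $T\cap\{u\leq C\}$ are compact, and (i)
follows.

By (i), $A$ omits all backward endpoints. It is an increasing union of open
arcs. If $\xi(s_1),\xi(s_2)\in A$, then $\xi([s_1,s_2])$ is the part of $A$
between them. This gives (ii).

For (iii), let $z_n$ tend to a point outside the closure of $\xi(\R)$. The
forward flow line from $z_n$ ends in $\xi(\R)$. By the Morse lemma it contains
a point $z_n'$ of a fixed compact set. By \eqref{qg},
$u(z_n')-u(z_n)\geq c\,d(z_n,z_n')-C\to\infty$.
\end{proof}

Since $E>0$, the image under $\tau$ of a flow line has hyperbolic speed
$\sqrt\lambda/|\nabla u|<2$. Hence $|X\log F_K|<1$, and $|\mu_K|=F_K/F$
decreases along the flow. Let $m_K(s)$ be its limit along $\gamma_s$ as
$u\to\infty$. The next lemma is the source of the concavity of $f_0$. It
assumes nothing about the boundary behaviour of $\tau$ or $F$.

\begin{lemma}\label{convex}
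For $K\in\g$ and $s_1<s_0<s_2$ we have
$m_K(s_0)\leq\max\{m_K(s_1),m_K(s_2)\}$.
\end{lemma}

\begin{proof}
Let $t=d(\tau,i)$ as before. The function $\Psi$ in \eqref{Psi} is even and
convex, so $\Psi'\geq0$ for $t\geq0$. Also
\[
\Psi-2\Psi'=2e^{-3t/2}\int_0^{2\pi}
\frac{\sin^2\theta\,d\theta}{(\cos^2\theta+e^{-2t}\sin^2\theta)^{1/2}}
\geq c(1+t)e^{-3t/2}.
\]
For $\eps>0$ put $N=(F_K+\eps\Psi(t))/F$. Since $|X\Psi(t)|\leq2\Psi'(t)$,
\begin{equation}\label{decr}
-XN\geq\eps c\,(1+t)e^{-3t/2}/F.
\end{equation}
So $N$ decreases along $\gamma_s$ to a limit $n(s)$, and $n$ is upper
semicontinuous. Suppose that the lemma fails. For small $\eps$, the maximum
$n_*=n(s_*)$ of $n$ on $[s_1,s_2]$ then exceeds $n(s_1)$ and $n(s_2)$. In
particular $n_*>0$. Consider the eigenfunction
\[
D=F_K+\eps\Psi(t)-n_*F=(N-n_*)F
\]
on $T=T(s_1,s_2)$.

On the boundary of $T$, $D$ is negative outside a compact set. So there is a
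constant $C$, independent of $\theta$, with $D\leq CF_{K(\theta)}^{-3}$ on that
boundary. For $\delta>0$, the compact sets
$\{s\in[s_1,s_2]:N(u,s)\geq n_*+\delta\}$ decrease with $u$ and have empty
intersection. So $D\leq\delta F$ in $T$ for large $u$. The maximum principle
gives $D\leq CF_{K(\theta)}^{-3}+\delta F$ on $T$. Letting $\delta\to0$ and
minimizing over $\theta$, we obtain
\[
D\leq Ce^{-3t/2}\quad\text{on }T.
\]

On the other hand, integrate \eqref{decr} along $\gamma_{s_*}$ from $u$ to
$u+1$. On this interval $t$ changes by at most $2$ and $F$ by a factor $e$. As
$N\geq n_*$ along $\gamma_{s_*}$, we get
\[
D\geq\eps c\,(1+t)e^{-3t/2}\quad\text{along }\gamma_{s_*}.
\]
Thus $t$ is bounded along $\gamma_{s_*}$ for $u\geq0$. Then $F_K+\eps\Psi(t)$
is bounded there while $F\to\infty$. So $n_*=0$, a contradiction.
\end{proof}

\section{The Classification}

\subsection{Manifolds without special orbits}

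\begin{proposition}
If $M=M^0$, then $M$ is of type \textup{(I)} or \textup{(II)}.
\end{proposition}

\begin{proof}
The horizontal trace of the Hessian of $u$ is $2w-3$ by \eqref{w}. The vertical
trace is $\langle d\log V,du\rangle=-2w$. So $\Delta_gu=-3$, and Bochner's
formula gives
\[
\tfrac12\Delta_gw\geq\tfrac12(2w-3)^2+2w^2-3w=(4w-3)(w-\tfrac32).
\]
In terms of the bounded function $\varphi=w^{-1/2}$, this says
\[
\Bigl(4-\frac3w\Bigr)\Bigl(1-\frac3{2w}\Bigr)
\leq3|d\varphi|^2-\varphi\,\Delta_g\varphi.
\]
As $M$ is complete with Ricci curvature bounded below, the Omori--Yau principle
\cite{Ya} provides a minimizing sequence for $\varphi$ along which
$|d\varphi|\to0$ and $\liminf\Delta_g\varphi\geq0$. Hence $w\leq\frac32$.

By \eqref{w}, $u$ is therefore superharmonic on $\D$. A finite superharmonic
function cannot tend to $+\infty$ along an open arc, as comparison with
multiples of harmonic measure shows. By Lemma~\ref{bdy}, $\xi$ is constant.
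Identify $\tilde\Sigma$ with $\cH$ so that $\xi=\infty$. Then $F\to0$ along
$\R$, by Lemma~\ref{bdy}(iii). If $\Sigma=\tilde\Sigma$, we are in type (I).

Otherwise, the generating deck transformation permutes the flow lines, so it
has the form $z\mapsto az+b$. If $a\neq1$, then $u$ is bounded on its axis. By
Lemma~\ref{apriori}(i), $u$ is then bounded on the forward flow lines, which
stay at bounded distance from that axis. This is absurd. So the transformation
is a translation, which we normalize to $z\mapsto z+1$. We are in type (II),
with $h$ given by the holonomy of the flat bundle $M\to\Sigma$.
\end{proof}

\subsection{Manifolds with special orbits}

\begin{proposition}
If $M\neq M^0$, then $M$ is of type \textup{(III)}.
\end{proposition}

\begin{proof}
\emph{Step 1: if $v$ is the vector of a rod, then $|\mu_v|\geq1$ on $M$.} Near
the open rod, $V$ is the distance $r$ to the rod times a smooth positive
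function. So $r\,\mathrm{grad}\log V$ is smooth and transverse to the rod, and
$X$ is a negative multiple of it. Hence each point of the open rod is the
forward limit of a flow line, and $s$ is a continuous local coordinate along
the rod.

Along the rod $\mu_v\times\mu_K=0$, so $\mu_K=p(K)\mu_v$ with $p\in\g^*$ and
$p(v)=1$. By \eqref{moment}, $\mu_v$ is parallel along the rod, while $\mu_K$
has nonzero derivative for $K\notin\R v$. So $p(K)$ is strictly monotone, and
$m_K=|p(K)|$ is not constant. A periodic function with the property of
Lemma~\ref{convex} is constant. Therefore $\Sigma=\tilde\Sigma$.

Suppose that $m_v(s)<1$ for some $s$. Choose $s_0,s_1$ on the rod with $s_0$
strictly between $s_1$ and $s$, and fix $K\notin\R v$. For small $\eps$ of the
appropriate sign, $m_{v+\eps K}(s_0)$ exceeds both $m_{v+\eps K}(s_1)$ and
$m_{v+\eps K}(s)$. This contradicts Lemma~\ref{convex}. So
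$|\mu_v|\geq m_v\geq1$.

\emph{Step 2: the boundary values of $\tau$.} Take $K_1=v$. Then
$f=1/|\mu_v|\leq1$, and
\[
\rho=\frac V{|\mu_v|^2}\leq V,\qquad
\eta=\frac{\langle\mu_v,\mu_{K_2}\rangle}{|\mu_v|^2}
\]
are continuous on all of $M/G$. Along flow lines ending at different points of
the rod, $\tau$ has different real limits $p(K_2)$. By the Schwarz--Pick lemma,
such forward rays are not at bounded distance from each other in $\D$. So $\xi$
is nonconstant and $A$ is a nonempty arc. Along $A$ we have
$\rho\leq F^{-2}\to0$. Thus $\tau$ extends holomorphically across $A$, and maps
it diffeomorphically onto an open interval $P\subset\R$.

\emph{Step 3: concavity.} For $s\in\xi^{-1}(A)$ put $\eta(s)=\tau(\xi(s))$ and
$\hat f(s)=1/m_v(s)$. Then $\eta(s)$ is continuous and weakly monotone, $f$
increases to $\hat f(s)\in(0,1]$ along $\gamma_s$, and
\[
m_K(s)=|\ell_K(\eta(s))|/\hat f(s).
\]
Let $s_1<s<s_2$ with $\eta(s_1)\neq\eta(s_2)$. Choose $K$ with
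$\ell_K(\eta(s_j))=\hat f(s_j)$ for $j=1,2$. Lemma~\ref{convex} gives
\begin{equation}\label{conc}
\hat f(s)\geq\ell_K(\eta(s)).
\end{equation}
Suppose that $s<s'$ and $\eta(s)=\eta(s')$. Since $A$ is open, there is $s_1<s$
with $\eta(s_1)\neq\eta(s)$. Then \eqref{conc} with $s_2=s'$ gives
$\hat f(s)\geq\hat f(s')$. The reverse inequality follows by symmetry. So
$\hat f(s)=f_0(\eta(s))$ for a function $f_0$ on $P$. By \eqref{conc}, $f_0$ is
concave, hence locally Lipschitz. By Dini's theorem, $f\to\hat f$ locally
uniformly in $s$. Lemma~\ref{bdy}(i) now shows that $f$ extends continuously to
$A$, with values $f_0\circ\tau$.

\emph{Step 4: $f_0$ is a rod function.} Near a point of $A$, use $\tau$ as
coordinate. By Lemma~\ref{rep}, $\nabla f$ is bounded, so $E\leq C/\rho$ by
\eqref{E}. A half-disc of radius $r$ about the point therefore has
$g_\Sigma$-diameter $O(\sqrt r)$. Since $M/G$ is complete, the inclusion
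$\Sigma\subset M/G$ extends continuously to $A$. It sends $A$ into the
boundary, because $V\to0$. It is injective on $A$, because $\eta$ is continuous
on $M/G$. So it embeds $A$ as an open interval in the boundary of $M/G$.

Consequently $P$ is divided, in a locally finite way, into pieces of rods. On a
piece with vector $v_j$ we have $1=|\mu_{v_j}|=|\ell_{v_j}|/f_0$. Choosing the
sign of $v_j$, we get $f_0=\ell_{v_j}$. Thus $f_0$ is a rod function, and
$F\leq F_{v_j}$ by Step~1.

\emph{Step 5: conclusion.} Identify $\Sigma$ with $\cH$ so that $A$ is $\R$ or
$(0,\infty)$. If $A=\R$, then $\tau$ is entire and preserves $\cH$, so it is
affine and $P=\R$. A positive concave function on $\R$ is constant, so
$f_0\equiv1$. Lemma~\ref{PL}, applied to $F_v-F$, gives $f\equiv1$. This
contradicts $E>0$.

Hence $A=(0,\infty)$, and $F\to0$ along $(-\infty,0)$ by Lemma~\ref{bdy}. By
Proposition~\ref{exist}, $F$ is the eigenfunction of type (III) attached to
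$(\tau,f_0)$. So $M^0$ is isomorphic to the union of the free orbits in the
corresponding model. In both manifolds the special orbits have codimension at
least two, so both are the metric completion of $M^0$. The isomorphism
therefore extends to an isometry, which is smooth by the Myers--Steenrod
theorem.
\end{proof}

To finish the proof of Theorem~\ref{main}, consider an isomorphism between two
of the models. By \eqref{intrinsic}, it induces a biholomorphism of the
surfaces $\Sigma$ which preserves $\tau$ and $F$. It also preserves the
holonomy. The types are distinguished by the presence of special orbits and by
$\pi_1(\Sigma)$.

In type (I), $\infty$ is the only boundary point at which $F$ does not tend to
zero, so it is fixed. In type (II), the lifted map also commutes with
$z\mapsto z+1$. In type (III), the arc $(0,\infty)$ along which $F\to\infty$ is
preserved, and $F$ determines $f_0$. This gives the stated substitutions.
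Conversely, these substitutions clearly induce isomorphisms. \qed

\section{Topology and Moduli}

Let $\mathbf e=(e_j)$ be a nonempty finite, semi-infinite or doubly infinite
sequence of integers. We write $M(\mathbf e)$ for the open linear plumbing of
disc bundles over $S^2$ with Euler numbers $e_j$.

\begin{corollary}\label{top}
A $4$-manifold admits a complete SDE metric of negative scalar curvature with
two linearly independent commuting Killing fields if and only if it is
diffeomorphic to $T^k\times\R^{4-k}$ with $0\leq k\leq3$, or to $M(\mathbf e)$
with $e_j\geq3$ for all $j$.
\end{corollary}

\begin{proof}
Types (I) and (II) give $\R^2\times G$ and $\R\times S^1\times G$. In type
(III), one rod gives $\R^3\times(G/S^1)$ and two rods give $\R^4$.

Suppose that there are more rods. Write $\ell_j=\ell_{v_j}$, and let $\eta_j$
be the corner between $P_j$ and $P_{j+1}$. The determinant of $(v_j,v_{j+1})$
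is $f_0(\eta_j)$ times the jump in slope at $\eta_j$, so these determinants are
all negative. Hence $v_{j-1}+v_{j+1}=e_jv_j$ with $e_j$ an integer, and $M$ is
$M(\mathbf e)$ up to orientation \cite{OR}, \cite[\S2]{CS1}. At $\eta_j$ we
have $\ell_{j-1}>\ell_j=\ell_{j+1}>0$. So $e_j>2$, in agreement with
\cite{CS1}.

Conversely, let all $e_j\geq3$. Put $\ell_0=1+\eta$, $\ell_1=1-\eta$ and
$\eta_0=0$, and let $v_0,v_1$ generate $\Lambda$. Define the other $\ell_j$ by
$\ell_{j-1}+\ell_{j+1}=e_j\ell_j$. Suppose inductively that
$\ell_{j-1}=\ell_j>0$ at $\eta_{j-1}$, and that $\ell_j$ and
$\ell_j-\ell_{j-1}$ have negative slope. Then
\[
\ell_{j+1}-\ell_j=(e_j-2)\ell_j+(\ell_j-\ell_{j-1})
\]
has negative slope, is positive at $\eta_{j-1}$, and is negative at the zero of
$\ell_j$. So it vanishes at a point $\eta_j>\eta_{j-1}$ where $\ell_j>0$, and
the induction continues. The same argument works to the left. Thus
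$\min_j\ell_j$ is a rod function on a suitable interval $P\subset(-1,1)$. Now
apply Theorem~\ref{main}(III), with $\tau$ a M\"obius map taking $(0,\infty)$
onto $P$.
\end{proof}

The moduli are equally explicit. Fix a chain of at least two rod vectors, and
choose the basis of $\g$ as in the last proof. The vectors determine the
corners and $f_0$. They also determine $P=(p_-,p_+)$, except where the chain
terminates. There the endpoint may lie anywhere beyond the last corner, up to
and including the zero of the last $\ell_j$. By the Nevanlinna representation,
the admissible maps are exactly
\begin{equation}\label{moduli}
\tau(z)=p_-+(p_+-p_-)\int_{(0,\infty)}\frac z{z+q}\,d\sigma(q),
\end{equation}
where $\sigma$ is a probability measure on $(0,\infty)$, uniquely determined by
$\tau$. Theorem~\ref{main} therefore gives the following.

\begin{corollary}
The complete toric SDE manifolds with a given chain of at least two rod vectors
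are classified, up to isomorphism, by a probability measure on $(0,\infty)$
modulo dilations, together with one real parameter for each end at which the
chain terminates.
\end{corollary}

\begin{example}
Take $f_0=1-|\eta|$ on $(-1,1)$, so that $M=\R^4$. If $\tau$ is the conformal
map onto the unit half-disc, then $f=1-|\tau|$ and we recover real hyperbolic
space. If $\sigma$ is a point mass, then $\tau$ maps onto all of $\cH$ and
$f=\frac12(|\tau-1|+|\tau+1|)-|\tau|$. This is the three-pole description of
the Bergman metric (cf.\ \cite{BCGP}).

Now let $\sigma$ consist of $k\geq2$ atoms, for this or any other chain. Then
\eqref{moduli} is a proper map $\cH\to\cH$ of degree $k$, with $k-1$ critical
points counted with multiplicity. The metric is complete and smooth, but
$(\rho,\eta)$ fail to be coordinates at the critical points. So every plumbing
in Corollary~\ref{top} carries complete toric SDE metrics which are not given
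by an eigenfunction on a subdomain of the hyperbolic plane.
\end{example}

\end{document}
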